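\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[top=3.2cm, bottom=3.2cm, left=2.5cm, right=2.5cm]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ran}{ran}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Resonant spaces for generic Anosov flows}
\author{Claude}
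\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider transitive Anosov flows on closed manifolds of arbitrary dimension. For an open and dense set of them, and for an open and dense set of the volume preserving ones, we show that the Pollicott-Ruelle resonance at zero on $k$-forms annihilated by the generator has multiplicity $\max(b_k-b_{k-1}+\dots\pm b_0,\,0)$, where the $b_j$ are the Betti numbers. This is the least value that topology allows. The generic order of vanishing at zero of the Ruelle zeta function is therefore an explicit topological quantity in every dimension. The result allows a flat twist, and it shows that for acyclic unitary twists the zeta function is generically holomorphic and non-zero at the origin, as Fried's conjecture requires. We also prove that, for a generic transitive Anosov flow, all other zeros and poles are simple.
\end{abstract}

\maketitle

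\section{Introduction}

This paper is about the Pollicott-Ruelle resonance at zero of an Anosov flow acting on differential forms. Its multiplicities determine the order of vanishing at zero of the Ruelle zeta function, and the basic question is whether this order is topological. Dyatlov and Zworski \cite{DZ17} showed that it is for contact flows on 3-manifolds. Ceki\'c and Paternain \cite{CP20,CP25} found that for other flows on 3-manifolds the winding cycle and the helicity enter, and that the order may jump under a time change. In higher dimensions, apart from algebraic examples and suspensions, the available computations concern deformations of hyperbolic geodesic flows \cite{KW,CDDP,HT}, and there too the order jumps. Here we compute it for an open and dense set of transitive Anosov flows on any manifold.

Let $M$ be a closed connected oriented manifold of dimension $n\geq 3$, and let $X$ be a smooth Anosov vector field with flow $\varphi_t$ and splitting $TM=\mathbb{R}X\oplus E_s\oplus E_u$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\mathbb{R}X\oplus E_u$ and $\mathbb{R}X\oplus E_s$. We fix a flat complex vector bundle $\E$, write $d$ for its covariant exterior derivative, and put $\Lie_X=d\iota_X+\iota_Xd$. The trivial line bundle is the main case. Let $\mathcal{D}'_{E_u^*}(M;\Omega^k\otimes\E)$ be the space of distributional $\E$-valued $k$-forms with wave front set in $E_u^*$. For $s\in\mathbb{C}$ set
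\[C_0^k(s):=\{u\in\mathcal{D}'_{E_u^*}(M;\Omega^k\otimes\E):\ \iota_Xu=0,\ (\Lie_X+s)^ju=0\text{ for some }j\}.\]
The \emph{multiplicity} $m_k(s):=\dim C_0^k(s)$ is finite. We write $\res_k(s)$ for the kernel of $\Lie_X+s$ in $C_0^k(s)$. Consider also the partial Euler characteristics
\[\chi_k:=b_k(M,\E)-b_{k-1}(M,\E)+\dots+(-1)^kb_0(M,\E).\]
The Morse inequalities of Dang and Rivi\`ere \cite{DR} give $m_k(0)\geq\chi_k$ (cf. Lemma \ref{l:morse}). We borrow a term from Morse theory.

\begin{definition}
We say that $X$ is \emph{perfect} if $m_k(0)=\max(\chi_k,0)$ for $k=0,\dots,n-1$.
\end{definition}

Let $\A$ be the set of transitive Anosov vector fields on $M$, and let $\A_\Omega\subset\A$ be the set of Anosov vector fields preserving a given volume form $\Omega$. Both carry the $C^\infty$ topology. Our main result is:

\begin{theorem}\label{t:main}
Let $\E$ be irreducible. Then
\begin{enumerate}
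\item the perfect vector fields form an open and dense subset of $\A$;
\item if $\E$ is unitary, they also form an open and dense subset of $\A_\Omega$.
\end{enumerate}
If $X$ is perfect, all forms in $C_0^k(0)$ are closed, and so $C_0^k(0)=\res_k(0)$.
\end{theorem}

For $n=3$, part (2) follows from \cite{CP20} together with our Lemma \ref{l:semisimple}. Contact flows form a nowhere dense subset of both spaces. The multiplicities conjectured for them in \cite[Conjecture 1]{CDDP} are different, and we do not address that conjecture.

\subsection{Ruelle zeta function}
If $\rho(\gamma)$ denotes parallel transport around the primitive closed orbit $\gamma$, of period $l_\gamma$, the Ruelle zeta function is
\[\zeta_\E(s):=\prod_\gamma\det\big(\mathrm{Id}-\rho(\gamma)e^{-sl_\gamma}\big).\]
It continues meromorphically to $\mathbb{C}$ by \cite{GLP,DZ16}. When $E_s$ is orientable, its order of vanishing at $s$ is
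\begin{equation}\label{e:order}
\sum_{k=0}^{n-1}(-1)^{k+\dim E_s}\,m_k(s),
\end{equation}
see \cite[Section 3]{CP20}. All our statements about $\zeta_\E$ refer to the connected components of $\A$ and $\A_\Omega$ on which $E_s$ is orientable.

\begin{corollary}\label{c:zeta}
For an open and dense set of $X$ in $\A$, and also in $\A_\Omega$, the untwisted Ruelle zeta function vanishes at zero to order
\[(-1)^{\dim E_s}\sum_{k=0}^{n-1}(-1)^k\max\big(b_k(M)-b_{k-1}(M)+\dots+(-1)^kb_0(M),\,0\big).\]
If $n$ is even, this number is zero.
\end{corollary}

The same method describes the rest of the spectrum.

\begin{theorem}\label{t:simple}
Let $\E$ be irreducible.
\begin{enumerate}
\item For a residual set of $X\in\A$ we have $\sum_{k=0}^{n-1}m_k(s)\leq1$ for all $s\neq0$. Thus every non-zero resonance is a simple zero or a simple pole of $\zeta_\E$.
\item For a residual set of $X\in\A_\Omega$ we have $\sum_{k=0}^{n-2}m_k(s)\leq1$ for all $s\neq0$. (Here $m_{n-1}=m_0$ always.)
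\end{enumerate}
\end{theorem}

Generic simplicity of resonances for expanding maps was recently proved by J\'ez\'equel \cite{J}, who points out that the question makes sense for Anosov flows.

\subsection{Acyclic twists}
Fried's conjecture \cite{F87} predicts that, for an acyclic unitary $\E$, the function $\zeta_\E$ is holomorphic and non-zero at $0$, and that $|\zeta_\E(0)|^{\pm1}$ is the Reidemeister torsion. The local constancy theorem of Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS} applies when $0$ is not a resonance. They verified this hypothesis for volume preserving flows on 3-manifolds and near geodesic flows of hyperbolic 3-manifolds. Humbert and Tao \cite{HT} verified it for geodesic flows of surfaces and generic, possibly non-unitary, acyclic twists. On the other hand, Becker and Lawton \cite{BL} have counterexamples to Fried's formula among negatively curved metrics. We obtain:

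\begin{corollary}\label{c:fried}
Let $\E$ be acyclic, and either unitary or irreducible. For an open and dense set of $X\in\A$, zero is not a resonance in any degree, so $\zeta_\E$ is holomorphic and non-zero at $0$. On this set, $\zeta_\E(0)$ depends only on the connected component of $\A$ containing $X$. If $\E$ is unitary, the set meets $\A_\Omega$ in an open and dense subset.
\end{corollary}

In each component, therefore, Fried's formula holds on an open and dense set as soon as it holds on some non-empty open set. We do not identify the value with the torsion in general; that is the modified Fried conjecture of Bismut and Shen \cite{BS}.

\subsection{Ideas of the proof}
The first variation of a resonance is an integral of a product of a resonant and a co-resonant form. The difficulty, raised in \cite{CP25} and \cite{CDDP}, is to show that such products do not vanish. For algebraic flows there are many linear relations among them. We prove in Proposition \ref{p:products} that for a dense set of flows there are essentially none.

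A relation survives multiplication by cutoffs which force an orbit to spend a long time near a closed orbit $\gamma$. In the limit it becomes a relation between explicit currents on the unstable and stable manifolds of $\gamma$. These currents range over countably many finite-dimensional spaces that depend only on the flow near $\gamma$, so the relation can be destroyed by perturbing homoclinic orbits away from $\gamma$. This step is inspired by the twisting condition of Bonatti and Viana \cite{BV}. Finally, some resonances leave zero only to second order, like the splitting resonance of \cite[Theorem 1.5]{CP20}. We reach them by using the first variation twice.

\medskip

Section \ref{s:prelim} collects the facts we need about resonant forms and their perturbations. Section \ref{s:local} localises resonant forms at a closed orbit, and Section \ref{s:products} proves the independence of products. Section \ref{s:time} treats time changes and proves Theorem \ref{t:simple}. Theorem \ref{t:main} and its corollaries are proved in Section \ref{s:main}, and Section \ref{s:examples} contains examples.

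\section{Preliminary results}\label{s:prelim}

We put $\nu:=n-1$ and write $\X$ for either $\A$ or $\A_\Omega$. The set $\A$ is open in the space of vector fields, by structural stability. A form is \emph{horizontal} if it is annihilated by $\iota_X$. We fix a smooth 1-form $\alpha$ with $\alpha(X)=1$, so that $w=\alpha\wedge\iota_Xw$ for every $n$-form $w$.

\subsection{Resonant and co-resonant forms}
We use the following facts from \cite{FS,DZ16}; see also \cite[Section 2]{CP20}. The resolvent $(\Lie_X+z)^{-1}$ continues meromorphically to $\mathbb{C}$. Its residue $\Pi$ at $z=s$ is a finite rank projector on $\mathcal{D}'_{E_u^*}$ which commutes with $d$ and $\iota_X$. The range $C^\bullet(s)$ of $\Pi$ consists of the forms in $\mathcal{D}'_{E_u^*}$ annihilated by a power of $\Lie_X+s$. Replacing $(X,\E)$ by $(-X,\E^*)$ gives the co-resonant spaces $C_*^\bullet(s)$, $C_{0*}^\bullet(s)$ and $\res^*_\bullet(s)$, which lie in $\mathcal{D}'_{E_s^*}$. Since $E_u^*\cap E_s^*=0$, the product $u\wedge v$ of $u\in\mathcal{D}'_{E_u^*}$ and $v\in\mathcal{D}'_{E_s^*}$ is defined; it includes the pairing of $\E$ with $\E^*$. The pairing $\int_Mu\wedge v$ is non-degenerate on $C^k(s)\times C_*^{n-k}(s)$, and $\int_M\Pi w\wedge v=\int_Mw\wedge v$ for $v\in C_*^\bullet(s)$.

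The complex $(C^\bullet(s),\iota_X)$ is exact, with homotopy $u\mapsto\Pi(\alpha\wedge u)$. Hence
\begin{equation}\label{e:exact}
C_0^k(s)=\iota_XC^{k+1}(s),\qquad\dim C^k(s)=m_k(s)+m_{k-1}(s).
\end{equation}
If $u$ is a horizontal $k$-form and $v$ is an $(n-k)$-form, then $u\wedge v=(-1)^k\alpha\wedge u\wedge\iota_Xv$. It follows that $\int_M\alpha\wedge u\wedge v$ is a non-degenerate pairing on $C_0^k(s)\times C_{0*}^{\nu-k}(s)$, for which $\Lie_X$ is antisymmetric.

Let $E$ be a degree preserving endomorphism of $\bigoplus_kC_0^k(s)$. With dual bases $u_i$, $v_i$ for this pairing, we associate to it the tensor $T_E:=\sum_iEu_i\otimes v_i$. For $f\in C^\infty(M)$,
\begin{equation}\label{e:trace}
\tr(\Pi fE)=\int_Mf\,\alpha\wedge\sum_iEu_i\wedge v_i.
\end{equation}
If $(\Lie_X+s)E=E(\Lie_X+s)=0$, then $T_E\in\bigoplus_k\res_k(s)\otimes\res^*_{\nu-k}(s)$.

\begin{lemma}\label{l:morse}
Let $r_k$ be the rank of $d$ on $C^k(0)$. Then $m_k(0)-r_k=\chi_k$. In particular $m_k(0)\geq\max(\chi_k,0)$, with equality if and only if $m_k(0)\,r_k=0$.
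\end{lemma}

\begin{proof}
By \cite[Theorem 2.1]{DR}, the complex $(C^\bullet(0),d)$ computes $H^\bullet(M,\E)$. Thus $\dim C^k(0)=b_k(M,\E)+r_k+r_{k-1}$. Compare with \eqref{e:exact} and use induction on $k$.
\end{proof}

\subsection{Perturbations}\label{s:pert}
Take a small circle around $s$ that encloses no other resonance of $X$. We use the perturbation theory of Guedes Bonthonneau \cite{GB}, in the form given in \cite[Sections 6 and 7.2]{CP20}; see \cite{CD,BS} for arbitrary flat bundles. For $X'$ near $X$ the circle contains no resonance, and the corresponding spectral projector $\Pi_{X'}$ has constant rank in each degree. For a smooth form $\phi$, the distribution $\Pi_{X'}\phi$ depends continuously on $X'$. Along $X_\eps=X+\eps Y$ it is $C^1$ in $\eps$, and its derivative at $\eps=0$ lies in $\mathcal{D}'_{E_u^*}$.

Choose smooth forms $\phi_j$ such that the $\Pi\phi_j$ form a basis of $C^\bullet(s)$. In the basis $\Pi_{X'}\phi_j$ of $\ran\Pi_{X'}$, the operators $d$ and $\iota_{X'}$ have matrices that are continuous in $X'$. By \eqref{e:exact}, the sum of the $m_k$ over the points inside the circle is constant. In particular, $m_k(0)$ is upper semicontinuous in $X$.

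These bases give isomorphisms $\Phi_\eps:C^\bullet(s)\to\ran\Pi_{X_\eps}$ with $\Phi_0=\mathrm{Id}$. A dot will denote the derivative at $\eps=0$. After replacing $\Phi_\eps$ by $\Phi_\eps(\mathrm{Id}-\eps\Pi\dot\Phi)$, we have $\Pi\dot\Phi=0$. Define $d_\eps$ and $\iota_\eps$ by $d\Phi_\eps=\Phi_\eps d_\eps$ and $\iota_{X_\eps}\Phi_\eps=\Phi_\eps\iota_\eps$. Differentiating and applying $\Pi$, we find
\begin{equation}\label{e:variation}
\dot d=0,\qquad\dot\iota=\Pi\iota_Y.
\end{equation}
If $Y=fX$, the horizontal forms do not change, and on them $\Lie_{X_\eps}=(1+\eps f)\Lie_X$. We may then take $\Phi_\eps$ to preserve horizontal forms, and the operator $L_\eps$ induced by $\Lie_{X_\eps}$ on $C_0^\bullet(s)$ satisfies
\begin{equation}\label{e:timevariation}
\dot L=\Pi f\Lie_X.
\end{equation}

When $\X=\A$ we call every vector field $Y$ \emph{admissible}. When $\X=\A_\Omega$ the admissible fields are the divergence free ones and those of the form $fX$. By Moser's theorem, $(1+\eps f)X$ is conjugate, through a diffeomorphism close to the identity, to an element of $\A_\Omega$ close to $X$. So any conjugacy invariant property that holds on a neighbourhood of $X$ in $\X$ also holds for $X+\eps Y$, if $Y$ is admissible and $\eps$ is small.

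\subsection{Volume preserving flows}
For $X\in\A_\Omega$ put $\omega:=\iota_X\Omega$. Multiplication by $\omega$ identifies $C_0^0(s)$ with $C_0^\nu(s)$. If $\E$ is unitary, then
\begin{equation}\label{e:extreme}
C_0^0(0)=H^0(M,\E),\qquad C_0^\nu(0)=H^0(M,\E)\,\omega,
\end{equation}
and similarly for co-resonant forms. This is \cite[Lemma 4.4]{CP20}, whose proof works in any dimension. Since the Euler characteristic vanishes, $\chi_\nu=b_n(M,\E)=b_0(M,\E)$. Hence $m_k(0)=\chi_k$ for $k=0$ and $k=\nu$.

\section{Localisation at a closed orbit}\label{s:local}

\subsection{A transversal}\label{s:transversal}
Fix $X_0\in\X$, a closed orbit $\gamma$ and a point $z_0\in\gamma$. Take a hypersurface transverse to $X_0$ that contains the local strong unstable and stable manifolds of $z_0$. Choose coordinates $z=(x,y)\in\mathbb{R}^\nu$ on it in which these manifolds are $\{y=0\}$ and $\{x=0\}$ respectively, and let $D$ be a product of small balls centred at $z_0=0$. In the dual coordinates $\zeta=(\xi,\eta)$ consider the cones
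\[\Gamma_c=\{|\xi|\leq c|\eta|\},\qquad\Gamma'_c=\{|\eta|\leq c|\xi|\}.\]
We trivialise $\E$ over the hypersurface by parallel sections, with fibre $V$. Horizontal resonant and co-resonant forms restrict to forms on the hypersurface with values in $V$ and $V^*$.

A \emph{transition} of $X$ is a diffeomorphism $h(z)=\varphi_{t(z)}(z)$ between connected open subsets of $D$, where $t>0$ is smooth. Parallel transport along the orbits gives $\rho(h)\in GL(V)$, which we include in the push-forward $h_*$ of $V$-valued forms.

We choose a small $c>0$, a high power $P(z)=\varphi_{\tau(z)}(z)$ of the return map of $X_0$ along $\gamma$, a small neighbourhood $\U\subset\X$ of $X_0$, and finally $D$, so that the following hold.
\begin{enumerate}
\item[(a)] For $X\in\U$, the restrictions of $E_u^*$ and $E_s^*$ to $TD$ lie in $\Gamma_{c/2}$ and $\Gamma'_{c/2}$. Every transition $h$ of $X$ satisfies $dh^{-T}(\Gamma_{3c})\cap\Gamma'_{3c}=\{0\}$.
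\item[(b)] On $D\cup P^{\pm1}(D)$, the map $\zeta\mapsto\zeta'=dP^{-T}\zeta$ sends $\Gamma_{3c}$ into $\Gamma_{c/2}$. Moreover $|\zeta'|\geq2|\zeta|$ if $\zeta\in\Gamma_{3c}$, and $|\zeta'|\leq|\zeta|/2$ if $\zeta'\notin\Gamma_{c/2}$. The map $P$ contracts $\{x=0\}$ by a factor of at least $2$. The same holds for $P^{-1}$ with the roles of $x$ and $y$ exchanged.
\item[(c)] The orbit segments from $z\in D$ to $P^{\pm1}(z)$ lie in a compact neighbourhood $\mathcal{V}$ of $\gamma$ that contains no other full orbit of $X_0$.
\end{enumerate}
Condition (a) can be met because the forward flow increases the ratio of the $E_s^*$ and $E_u^*$ components of a covector by at most a fixed factor, uniformly near $X_0$. Note that $\tau$ equals a constant $\tau_0$ on both coordinate planes. We shall work in the Baire space
\[\mathcal{N}:=\{X\in\U:\ X=X_0\text{ on }\mathcal{V}\}.\]
The maps $P$ and $\tau$ are the same for all $X\in\mathcal{N}$.

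\subsection{Local transfer operators}
Fix $\kappa\in C_c^\infty(D)$ equal to $1$ near $0$. On $V$-valued and $V^*$-valued forms respectively, define
\[\T_sw:=\kappa\,P_*(e^{-s\tau}w),\qquad\T'_sw:=\kappa\,e^{-s\tau}P^*w.\]
The same formulas define operators on sections of the bundles of 1-jets of forms, and everything in this section applies to them as well. If $u\in\res_k(s)$, then $\varphi_t^*u=e^{-st}u$. So for $g\in C_c^\infty(D)$,
\begin{equation}\label{e:cutoff}
\T_s^N(gu)=g_Nu,\qquad g_N:=(g\circ P^{-N})\prod_{j=0}^{N-1}\kappa\circ P^{-j}\in C_c^\infty(D).
\end{equation}
The same holds for $\T_s'$ and co-resonant forms.

Let $\Psi$ be a Fourier multiplier of order zero on $\mathbb{R}^\nu$ whose symbol, for large $\zeta$, vanishes on $\Gamma_c$ and equals $1$ outside $\Gamma_{2c}$. For $R>0$ let $\HH_R$ be the Banach space with norm
\[\|w\|_R:=\|\Psi w\|_{H^R}+\|(1-\Psi)w\|_{H^{-R}}.\]
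Define $\HH_R'$ in the same way with the cones $\Gamma'$. By (a), $gu\in\HH_R$ for all large $R$. The next lemma is a local case of the arguments of \cite{BT,FRS}.

\begin{lemma}\label{l:qc}
The operator $\T_s$ is bounded on $\HH_R$, with essential spectral radius at most $C2^{-R}$, where $C$ is independent of $R$. The same holds for $\T_s'$ on $\HH_R'$.
\end{lemma}

\begin{proof}
Split $w$ and $\T_sw$ using $\Psi$ and $1-\Psi$. By (b), the term $\Psi\T_s(1-\Psi)$ is smoothing. The term $(1-\Psi)\T_s\Psi$ is compact, because $\T_s:H^R\to H^{-R}$ is compact.

Conjugate $\Psi\T_s$ by $(1-\Delta)^{R/2}$. The result is the change of variables by $P$ composed with a pseudodifferential operator of order zero. Its principal symbol is bounded by $C(|\zeta'|/|\zeta|)^R$ and vanishes for $\zeta'\in\Gamma_c$, so it is bounded by $C2^{-R}$. In the same way $\T_s$, acting on $H^{-R}$ and microlocalised to $\Gamma_{3c}$, has principal symbol bounded by $C(|\zeta|/|\zeta'|)^R\leq C2^{-R}$. Modulo compact operators, the norm of an operator of order zero is the supremum of its principal symbol. Hence $\|\T_sw\|_R\leq C2^{-R}\|w\|_R+\|Kw\|$ with $K$ compact. Nussbaum's formula \cite{N} for the essential spectral radius concludes the proof.
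\end{proof}

For $\mu\neq0$ and $g\in C_c^\infty(D)$, let $Q_{\mu,g}u$ be the residue at $\lambda=\mu$ of $(\lambda-\T_s)^{-1}(gu)$. By Lemma \ref{l:qc} it is defined in $\HH_R$ for all large $R$, and it is annihilated by a power of $\T_s-\mu$. It does not depend on $R$, by uniqueness of meromorphic continuation from large $|\lambda|$. We define $Q'_{\mu,g}v$ for co-resonant forms in the same way.

\begin{lemma}\label{l:local}
Let $X\in\mathcal{N}$ and $u\in\res_k(s)$.
\begin{enumerate}
\item $Q_{\mu,g}u$ is a finite sum $\sum_Ia_I(x)\,\partial_y^I\delta(y)$ with smooth compactly supported $a_I$.
\item If $Q_{\mu,g}u=0$ for all $\mu\neq0$ and all $g$, then $u=0$.
\end{enumerate}
The same holds for co-resonant forms, with $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
The distribution $e=Q_{\mu,g}u$ lies in the range of every power of $\T_s$. So the backward $P$-orbit of any point of its support stays in the support of $\kappa$, which forces $y=0$. Thus $e$ has the stated form with distributional coefficients. Since $e\in\HH_R$ for all large $R$, its wave front set lies in $\Gamma_{2c}$, which contains no non-zero covector with $\eta=0$. Therefore $a_I=\pm\frac1{I!}\int y^Ie\,dy$ is smooth. This proves (1).

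Under the hypothesis of (2), for every large $R$ there is an $l$ such that
\begin{equation}\label{e:decay}
\|\T_s^N(gu)\|_R\leq C_R\,(2C2^{-R})^N\|g\|_{C^l}\qquad\text{for all }N\text{ and }g.
\end{equation}
Restriction to $\{x=0\}$ is continuous from $\HH_R$ to distributions. Let $u_0(y)=u(0,y)$, where we keep all the components of $u$, and let $e_j$ be a basis of the dual of the fibre. Suppose that $g(0,\cdot)$ is supported in a ball around $0$ on which $\kappa(0,\cdot)=1$. Changing variables by $P^N$, we get
\[\big\langle\T_s^N(gu)|_{x=0},e_j\big\rangle=\big\langle u_0,\ g(0,\cdot)\,\mathbf{a}_Ne_j\big\rangle,\qquad\mathbf{a}_N(y)=\mathbf{a}(y)\,\mathbf{a}(Py)\cdots\mathbf{a}(P^{N-1}y),\]
where $\mathbf{a}$ is a smooth invertible matrix function. Since $P$ contracts $\{x=0\}$, the derivatives of its iterates there are bounded. Hence $\|\mathbf{a}_N^{-1}\|_{C^l}\leq C_l\Lambda^N$, with $\Lambda$ independent of $l$.

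Any test section $\phi$ supported in the ball can thus be written as $\sum_jg_{N,j}(0,\cdot)\,\mathbf{a}_Ne_j$ with $\|g_{N,j}\|_{C^l}=O(\Lambda^N)$. By \eqref{e:decay}, $\langle u_0,\phi\rangle=O\big((2C2^{-R}\Lambda)^N\big)$. Taking $R$ large and letting $N\to\infty$, we conclude that $u_0=0$ near $0$.

Regard $u$ as a section of $\Omega^k\otimes\E$. Its restrictions to weak stable plaques are defined, because $E_u^*\cap E_s^*=0$, and they depend continuously on the plaque. By what we have shown and the equation $\varphi_t^*u=e^{-st}u$, they vanish on the whole weak stable leaf of $\gamma$. This leaf is dense, so they vanish on every plaque. A smooth measure disintegrates along the plaques with conditional densities that are smooth along the plaques, with derivatives continuous in the transverse direction \cite{LMM,W}. Apply Fubini's theorem to mollifications of $u$, whose restrictions converge uniformly in the plaque. This gives $u=0$ (cf. \cite{W} and \cite[Lemma 3.8]{LP}).
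\end{proof}

\section{Products of resonant and co-resonant forms}\label{s:products}

From now on $\E$ is irreducible. Put $\mathcal{P}=\{0,\dots,\nu\}$ if $\X=\A$, and $\mathcal{P}=\{0,\dots,\nu-1\}$ if $\X=\A_\Omega$. We consider three types of product $B(u,v)$ of horizontal forms of degrees $p$ and $q$.
\begin{enumerate}
\item[(I)] $p\in\mathcal{P}$, $q=\nu-p$, and $B(u,v)=u\wedge v$.
\item[(II)] $\X=\A$, $1\leq p\leq\nu$, $q=\nu+1-p$, and $B(u,v)$ is the map $Y\mapsto\iota_Yu\wedge v$.
\item[(III)] $\X=\A_\Omega$, $1\leq p\leq\nu$, $q=\nu+1-p$, and $B(u,v)=d\beta$, where $\beta=\beta(u,v)$ is the 1-form defined by $\beta(Y)\,\omega=\iota_Yu\wedge v$.
\end{enumerate}
These products make sense on transversals and are natural under transitions. Types (I) and (II) are bilinear bundle maps, and type (III) is a bilinear bundle map applied to the 1-jets of $u$ and $v$.

We extend $B$ linearly to tensors $T=\sum_pT_p$, where $T_p$ has bidegree $(p,q)$. Put $T^\circ:=T$ for types (I) and (II), and $T^\circ:=\sum_{p=2}^{\nu-1}T_p$ for type (III).

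\begin{prop}\label{p:products}
There is a dense set of $X\in\X$ with the following property. Let $T\in\bigoplus_p\res_p(s)\otimes\res_q^*(s)$, where $s$ is arbitrary for type {\rm(I)} and $s=0$ for types {\rm(II)} and {\rm(III)}. If $B(T)=0$, then $T^\circ=0$.
\end{prop}

We call such vector fields \emph{non-degenerate}. Since $X_0$ was arbitrary and $\U$ can be taken arbitrarily small, it suffices to find one in $\mathcal{N}$.

A \emph{model tensor} is a finite sum $T=\sum_ie_i\otimes e_i'$ of terms of the relevant bidegrees, compactly supported in $D\times D$, in which
\[e_i=\sum_Ia_{iI}(x)\,\partial_y^I\delta(y),\qquad e_i'=\sum_Ja'_{iJ}(y)\,\partial_x^J\delta(x)\]
are finite sums with smooth coefficients. The coefficients are forms with values in $V$ and $V^*$. For type (III) they are 1-jets of such forms, and the operation $T\mapsto T^\circ$ includes the projection to 0-jets in both factors. For a transition $h$ we put
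\[B(h,T):=\sum_iB(h_*e_i,e_i').\]
The manifolds $h(\{y=0\})$ and $\{x=0\}$ are transverse. So $B(h,T)$ is a well defined distribution, supported at their isolated intersection points, and it depends smoothly on $h$.

\subsection{An algebraic lemma}
Let $\mathfrak{g}$ be the Lie algebra of polynomial vector fields on $\mathbb{R}^\nu$. If $\X=\A_\Omega$, we keep only the divergence free ones and take $\omega=dz_1\wedge\dots\wedge dz_\nu$. By a \emph{small map} we mean a map $k=e^{\eps_1Y_1}\circ\dots\circ e^{\eps_jY_j}$ with $Y_i\in\mathfrak{g}$. A statement holds \emph{for small maps} if, for each choice of $Y_1,\dots,Y_j$, it holds for all sufficiently small $\eps_i$.

\begin{lemma}\label{l:algebra}
Let $T=\sum_ie_i\otimes e_i'$ be as above but with scalar coefficients, and with $\{y=0\}$ and $\{x=0\}$ replaced by two submanifolds of complementary dimensions that meet transversally at $0$. Suppose that $\sum_iB(k_*e_i,e_i')=0$ on a fixed small ball around $0$, for small maps $k$. Then $T^\circ=0$ near $(0,0)$.
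\end{lemma}

\begin{proof}
Let $\mathfrak{B}$ be the complex vector space of constant bilinear forms $b$ on the fibres such that $\sum_ib(k_*e_i,e_i')=0$ on the ball, for small maps $k$. It contains the components of $B$.

The Lie derivative along $Y$ has the form $\partial_Y+\sigma_z(Y)$. Here $\partial_Y$ acts on components, and the matrix $\sigma_z(Y)$ depends linearly on the first and second derivatives of $Y$ at $z$. Let $b\in\mathfrak{B}$. Replacing $k$ by $e^{\eps Y}\circ k$ and differentiating, we get $\sum_ib(\Lie_Yk_*e_i,e_i')=0$. Constant fields $Y$ show that the term $\partial_Y$ contributes zero for every $Y$. Thus $\sum_ib(\sigma_z(Y)k_*e_i,e_i')=0$. For linear $Y$ we have $\sigma_z(Y)=\sigma_0(Y)$, and for quadratic $Y$ we have $\sigma_z(Y)=\sigma_0(Y)+\sum_jz_j\sigma_0(\partial_jY)$. It follows that
\begin{equation}\label{e:stable}
b\in\mathfrak{B}\quad\Longrightarrow\quad b(\sigma_0(Y)\,\cdot\,,\cdot)\in\mathfrak{B}\qquad\text{for linear or quadratic }Y\in\mathfrak{g}.
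\end{equation}

Write $\Lambda^p$ for the space of constant complex $p$-forms and $\iota_j$ for contraction with $\partial_j$. We claim that $\mathfrak{B}$ contains forms $b$ which involve only 0-jets and only the degrees occurring in $T^\circ$, and whose components in each bidegree $(p,q)$ have no common null vector in $\Lambda^q$. For type (I) take $a\wedge a'$. For type (II) take the forms $\iota_ja\wedge a'$, and note that the $\iota_ja$ span $\Lambda^{p-1}$.

For type (III) there is nothing to prove if $\nu=2$. Otherwise choose distinct indices $i,j,l$ and the divergence free field $Y=\frac12z_i^2\partial_l$. Then $\sigma_0(Y)$ sends a 1-jet with value $a$ to the 1-jet with value zero whose only non-zero derivative is $dz_i\wedge\iota_la$, in the direction $\partial_i$. Applying \eqref{e:stable} to the component $\partial_i\beta_j-\partial_j\beta_i$ of $B$, we find that $\mathfrak{B}$ contains
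\[(a,a')\mapsto dz_i\wedge\iota_j\iota_la\wedge a'.\]
These forms vanish for $p=1$ and $p=\nu$. For $2\leq p\leq\nu-1$, the forms $dz_i\wedge\iota_j\iota_la$ span $\Lambda^{p-1}$. This proves the claim.

The linear fields in $\mathfrak{g}$ act on $\Lambda^p$ by the usual representation of $\mathfrak{gl}_\nu$, or of $\mathfrak{sl}_\nu$ when $\X=\A_\Omega$. For the degrees $p$ occurring in $T^\circ$, these representations are irreducible and pairwise non-isomorphic. By Jacobson's density theorem, the algebra they generate is $\bigoplus_p\End\Lambda^p$. Together with \eqref{e:stable} and the claim, this shows that $\mathfrak{B}$ contains every bilinear form on $\Lambda^p\times\Lambda^q$, for each such $p$.

Taking for $k$ the small translations, we obtain $T^\circ(z-w,z)=0$ for $z$ in the ball and all small $w$. By transversality, this expression is a smooth function of $w$ with values in distributions in $z$. Hence $T^\circ=0$ near $(0,0)$.
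\end{proof}

\subsection{Homoclinic transitions}
The next lemma is a variant of the fact that the closed orbits of a transitive Anosov flow generate the fundamental group \cite{A}.

\begin{lemma}\label{l:span}
Let $X\in\mathcal{N}$, and let $O\subset D\cap\{y=0\}$ and $O'\subset D\cap\{x=0\}$ be non-empty and relatively open. Then the matrices $\rho(h)$, for transitions $h$ that take a point of $O$ into $O'$, span $\End V$.
\end{lemma}

\begin{proof}
Fix $z\in O$, $z'\in O'$ and a small $\eps>0$. A \emph{chain} is a finite sequence of orbit segments of length at least one, each ending within $\eps$ of the start of the next. We regard it as a path by joining the gaps with short geodesics. By transitivity, any two points are joined by a chain. Let $G\subset\pi_1(M,z)$ be the semigroup of classes of closed chains.

Take a sufficiently dense finite set of points $p_j$, one of which is $z$. Choose chains $c_j$ from $z$ to $p_j$ and $c_j'$ from $p_j$ to $z$. If $p_i$ and $p_j$ are $\eps$-close, then $c_i[p_i,p_j]c_j'$ and $c_jc_j'$ are closed chains. So the loops $c_i[p_i,p_j]c_j^{-1}$ lie in the group generated by $G$, and this group is therefore $\pi_1(M,z)$. The span of the parallel transports along $G$ is an algebra, and it contains their inverses by the Cayley-Hamilton theorem. By Burnside's theorem it is $\End V$.

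Now concatenate the backward orbit of $z$, a closed chain, a fixed chain from $z$ to $z'$, and the forward orbit of $z'$. By the shadowing lemma, there is an orbit close to this concatenation. It passes through the local weak unstable manifold of $z$ and later through the local weak stable manifold of $z'$. So it crosses $O$ and later $O'$, and the parallel transport between these crossings is the one along the chains.
\end{proof}

\begin{lemma}\label{l:generic}
Let $\mathcal{K}$ be a finite-dimensional space of model tensors of a given type. For an open and dense set of $X\in\mathcal{N}$, every $T\in\mathcal{K}$ such that $B(h,T)=0$ for all transitions $h$ of $X$ satisfies $T^\circ=0$.
\end{lemma}

\begin{proof}
Let $Z(X)\subset\mathcal{K}$ be the subspace on which all $B(h,\cdot)$ vanish. It is cut out by finitely many linear conditions, and these vary continuously with $X$. Each of them can be taken to depend only on the germ of $X$ along a compact segment $\sigma_i$, either of $\gamma$ or of an orbit homoclinic to $\gamma$. Thus $\dim Z(X)$ is upper semicontinuous, and it is locally constant on an open and dense set. Take $X$ in this set and suppose that $T\in Z(X)$ has $T^\circ\neq0$.

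In coordinates $(x,y;x',y')$ on $D\times D$, write
\[T^\circ=\sum_{I,J}t_{IJ}(x,y')\,\partial_y^I\delta(y)\,\partial_{x'}^J\delta(x').\]
Let $t$ be a non-zero component of one of the $t_{IJ}$. It is a smooth function with values in $V\otimes V^*=\End V$. Among the products $O\times O'$ of open sets on which $t$ does not vanish, choose one for which the span $S$ of the values of $t$ has minimal dimension. Then the values of $t$ on any non-empty open subset of $O\times O'$ span $S$. After shrinking $O$, we may assume that it misses $\gamma$ and the orbits containing the $\sigma_i$.

By Lemma \ref{l:span}, there is a transition $h$ taking some $z\in O$ to some $z'\in O'$, such that $\tr(\rho(h)\,\cdot)$ is not identically zero on $S$. Hence the scalar tensor $\tr(\rho(h)T^\circ)$ does not vanish on any neighbourhood of $(z,z')$.

The past of $z$ and the future of $z'$ lie in $\mathcal{V}$. By (c), the orbit segment from $z$ to $z'$ must therefore leave $\mathcal{V}$. Choose a small flow box there, disjoint from $\mathcal{V}$ and from the $\sigma_i$, which this segment crosses once. In the box $X=\partial_t$, and if $\X=\A_\Omega$ we choose the coordinates so that $\Omega=dt\wedge dz_1\wedge\dots\wedge dz_\nu$. Near $z$ we have $h=h_2\circ h_1$, where $h_1$ ends, and $h_2$ starts, on the cross-section of the box.

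Every field in $\mathfrak{g}$ agrees near $0$ with a compactly supported field on the cross-section, which is divergence free if $\X=\A_\Omega$. Add small multiples of such fields to $X$, in consecutive time slices of the box. For any small map $k$ this produces $X'\in\mathcal{N}$ close to $X$, with a transition equal to $h_2\circ k\circ h_1$ near $z$ and with the same parallel transport as $h$.

The germs along the $\sigma_i$ are unchanged, so $Z(X')\subset Z(X)$. The dimensions agree, and hence $T\in Z(X')$. Thus the scalar tensor obtained by transporting $\tr(\rho(h)T)$ to the cross-section, by $h_1$ in the first factor and by $h_2^{-1}$ in the second, satisfies the hypothesis of Lemma \ref{l:algebra}. So $\tr(\rho(h)T^\circ)$ vanishes near $(z,z')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:products}]
\textbf{Step 1: localising a relation.} Let $X\in\mathcal{N}$, and suppose that $T=\sum_iu_i\otimes v_i$ satisfies $B(T)=0$ and $T^\circ\neq0$. For type (III), replace $u_i$ and $v_i$ by their 1-jets on $D$. Then in all cases $B$ is bilinear over smooth functions.

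For a transition $h$, each $h_*u_i$ equals $u_i$ multiplied by one and the same smooth function, which is $1$ when $s=0$. By \eqref{e:cutoff}, for all $g$, $g'$, $N$ and $N'$,
\[\sum_iB\big(h_*\T_s^N(gu_i),\ \T_s'^{\,N'}(g'v_i)\big)=0.\]
By (a), the pairing of $B(h_*w,w')$ with a test function is a bounded bilinear form on $\HH_R\times\HH_R'$. Multiply the identity by $\lambda^{-N-1}\lambda'^{\,-N'-1}$, sum over $N$ and $N'$, continue meromorphically and take residues. With $Q=Q_{\mu,g}$ and $Q'=Q'_{\mu',g'}$ we obtain
\[B(h,\widetilde T)=0\quad\text{for all transitions }h,\qquad\widetilde T:=\sum_iQu_i\otimes Q'v_i.\]
By Lemma \ref{l:local}(1), $\widetilde T$ is a model tensor. By Lemma \ref{l:local}(2), the maps $Q$ separate the points of $\res_p(s)$, and the maps $Q'$ separate those of $\res_q^*(s)$. They preserve degrees and commute with the projection from 1-jets to 0-jets. We can therefore choose $\mu,\mu',g,g'$ so that $\widetilde T^\circ\neq0$.

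\textbf{Step 2: countably many model spaces.} We show that $\widetilde T$ can be taken in a countable union of finite-dimensional spaces $\mathcal{K}$ of model tensors which do not depend on $X\in\mathcal{N}$. If $s=0$ this follows from Lemma \ref{l:qc}. Indeed, $\T_0$ and $\T_0'$ do not depend on $X$, and the factors of $\widetilde T$ lie in generalised eigenspaces of finite dimension in $\HH_R$ and $\HH_R'$, for some integer $R$.

If $s\neq0$, the product is of type (I), and we pass to top order coefficients. Let $e=\sum_{|I|\leq m}a_I(x)\partial_y^I\delta(y)$ and $a=(a_I)_{|I|=m}$. Since $\tau=\tau_0$ on $\{y=0\}$, the top order coefficients of $\T_se$ are $e^{-s\tau_0}\mathcal{S}_ma$, where
\[\mathcal{S}_ma=\mathbf{b}_m\cdot a\circ P^{-1}\]
and $\mathbf{b}_m$ is a smooth compactly supported matrix function independent of $s$ and $X$. The map $P^{-1}$ contracts $\{y=0\}$, so the chain rule shows that $\mathcal{S}_m$ has essential spectral radius $O(2^{-R})$ on $C^R$. Hence its smooth generalised eigenvectors with non-zero eigenvalue lie in countably many finite-dimensional spaces. If $e$ is a generalised eigenvector of $\T_s$ with non-zero eigenvalue, then $a$ belongs to one of these spaces, and $y^Ie=\pm I!\,a_I(x)\delta(y)$ for $|I|=m$.

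Write each component of $\widetilde T$ with linearly independent second factors. The first factors are then generalised eigenvectors of $\T_s$ with eigenvalue $\mu$. Let $m$ be their maximal order, and multiply them by a monomial $y^I$ with $|I|=m$ that does not annihilate $\widetilde T$. Then do the same in the second factor. The resulting model tensor is non-zero, is still annihilated by every $B(h,\cdot)$, and lies in one of countably many fixed finite-dimensional spaces.

\textbf{Step 3: conclusion.} By Baire's theorem, some $X\in\mathcal{N}$ satisfies the conclusion of Lemma \ref{l:generic} for all these spaces $\mathcal{K}$. By Steps 1 and 2, this $X$ is non-degenerate.
\end{proof}

\section{Time changes}\label{s:time}

Put $m(s):=\sum_{k\in\mathcal{P}}m_k(s)$ and $U(s):=\bigoplus_{k\in\mathcal{P}}C_0^k(s)$. We say that a resonance $s$ of $X$ \emph{does not split} if, for every $X'\in\X$ near $X$, there is only one point $s'$ near $s$ with $m(s')>0$. When $s=0$ we also require that $s'=0$.

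\begin{lemma}\label{l:semisimple}
If $X$ is non-degenerate and $s$ does not split, then $\Lie_X+s=0$ on $U(s)$.
\end{lemma}

\begin{proof}
Let $N=\Lie_X+s$ on $U(s)$. Suppose that $N\neq0$, and let $j\geq1$ be the largest integer with $N^j\neq0$. Consider the time change $(1+\eps f)X$. The operator $L_\eps$ of Section \ref{s:pert} has a single eigenvalue $-s_\eps$ on $U(s)$, and $s_\eps$ is $C^1$ because it is a multiple of the trace.

If $s=0$, differentiate $\tr L_\eps^j=0$. If $s\neq0$, differentiate $\tr(L_\eps+s_\eps)^{j+1}=0$, and use $\tr N^j=0$ and $\Lie_XN^j=-sN^j$. In both cases \eqref{e:timevariation} gives $\tr(\Pi fN^j)=0$ for all $f$. By \eqref{e:trace}, the tensor $T_{N^j}$ has vanishing product of type (I). Since $N^{j+1}=0$, it lies in $\bigoplus_k\res_k(s)\otimes\res^*_{\nu-k}(s)$. Proposition \ref{p:products} gives $N^j=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:simple}]
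Let $K\subset\mathbb{C}\setminus\{0\}$ be compact. The set of $X$ with $m\leq1$ on $K$ is open by Section \ref{s:pert}, and it suffices to show that it is dense.

Given $X_1\in\X$, choose a bounded open set $W\supset K$ with $0\notin\overline W$ and with no resonance of $X_1$ on its boundary. Near $X_1$, the number of points $s\in W$ with $m(s)>0$ is bounded and lower semicontinuous. So it is constant on open sets $\U$ arbitrarily close to $X_1$. For $X\in\U$ none of these points splits. By Lemma \ref{l:semisimple}, $\Lie_X$ is scalar on each $U(s)$ when $X\in\U$ is non-degenerate, and by continuity this holds for all $X\in\U$.

Take a non-degenerate $X\in\U$ and one of the points $s$. Then $L_\eps$ is scalar on $U(s)$ for every time change. By \eqref{e:timevariation}, and since $s\neq0$, the operator $\Pi f$ is scalar on $U(s)$ for every $f$. If $m(s)\geq2$, there is a non-zero degree preserving endomorphism $E$ of $U(s)$ with trace zero. Then $\tr(\Pi fE)=0$ for all $f$, which contradicts \eqref{e:trace} and Proposition \ref{p:products}. Hence $m(s)=1$. The statement about $\zeta_\E$ follows from \eqref{e:order}.
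\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

In this section $s=0$, and we drop it from the notation. If $\X=\A_\Omega$, we assume that $\E$ is unitary.

The set of perfect vector fields is open, because the $m_k$ are upper semicontinuous and are bounded below as in Lemma \ref{l:morse}. If $X$ is perfect, then for each $k$ either $C_0^k=0$ or $d=0$ on $C^k$. This gives the last assertion of the theorem.

It remains to prove density. By upper semicontinuity, every non-empty open subset of $\X$ contains a non-empty open set $\U$ on which all the $m_k$ are constant. We show that $\U$ contains a perfect vector field. For $X\in\U$ and $X'$ near $X$, the range of $\Pi_{X'}$ is the space $C^\bullet$ of $X'$, so $0$ does not split. By Lemma \ref{l:semisimple}, \eqref{e:extreme} and duality, every non-degenerate $X\in\U$ satisfies
\begin{equation}\label{e:ss}
C_0^k=\res_k,\qquad C_{0*}^k=\res_k^*\qquad\text{for all }k.
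\end{equation}

\subsection{Volume preserving flows on 3-manifolds}
Suppose that $\X=\A_\Omega$ and $n=3$. By \eqref{e:extreme} only $k=1$ needs attention, and we use \cite[Theorem 4.1]{CP20}. If $b_1(M)>0$, the condition $[\omega]\neq0$ is open and dense, and it implies that $\dim\res_1=b_1(M,\E)-b_0(M,\E)=\chi_1$.

If $b_1(M)=0$, the helicity is a non-zero quadratic form on the divergence free fields. So it is non-zero on an open and dense set, and there $\dim\res_1=b_1(M,\E)$. This equals $\max(\chi_1,0)$, because either $\E$ is trivial or $b_0(M,\E)=0$. In both cases \eqref{e:ss} provides a perfect vector field in $\U$.

\subsection{The remaining cases}
Assume now that either $\X=\A$ and $0\leq k\leq\nu$, or $\X=\A_\Omega$, $\nu\geq3$ and $1\leq k\leq\nu-1$. By Lemma \ref{l:morse} and \eqref{e:extreme}, it is enough to prove that $m_kr_k=0$ for non-degenerate $X\in\U$.

\begin{lemma}\label{l:trace}
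Let $X\in\U$ be non-degenerate, and let $S:C^k\to C^{k+1}$ be linear. If $\tr(\Pi\iota_YS)=0$ for all admissible $Y$, then $\iota_XS=0$ on $C^k$ and $S\iota_X=0$ on $C^{k+1}$.
\end{lemma}

\begin{proof}
Let $u_i$ be a basis of $C^k$ and let $v_i\in C_*^{n-k}$ be the dual basis. Put $a_i=Su_i$ and $\Theta=\sum_ia_i\otimes v_i$. Then
\begin{equation}\label{e:expand}
\tr(\Pi\iota_YS)=\int_M\sum_i\iota_Ya_i\wedge v_i=\int_M\alpha\wedge\sum_i\big((-1)^k\,\iota_Ya_i\wedge\iota_Xv_i-\iota_Y\iota_Xa_i\wedge v_i\big).
\end{equation}
Taking $Y=fX$, we see that $(\iota_X\otimes\iota_X)\Theta$ has vanishing product of type (I). By \eqref{e:ss} and Proposition \ref{p:products}, $(\iota_X\otimes\iota_X)\Theta=0$. Consequently the two tensors
\[T_{k+1}:=(-1)^k(1\otimes\iota_X)\Theta,\qquad T_k:=-(\iota_X\otimes1)\Theta\]
are horizontal in both factors. By \eqref{e:ss} they lie in $\res_p\otimes\res^*_{\nu+1-p}$, for $p=k+1$ and $p=k$ respectively. Up to sign they represent $S\iota_X$ and $\iota_XS$, so we must show that $T:=T_k+T_{k+1}$ is zero.

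If $\X=\A$, then \eqref{e:expand} says that $T$ has vanishing product of type (II). Hence $T=0$.

If $\X=\A_\Omega$, then \eqref{e:expand} says that $\int_M\beta(T)\wedge\iota_Y\Omega=0$ for every divergence free $Y$. The forms $\iota_Y\Omega$ are all the closed $\nu$-forms, so $\beta(T)$ is exact by de Rham's theorem. In particular $T$ has vanishing product of type (III), and thus $T_p=0$ for $2\leq p\leq\nu-1$. As $\nu\geq3$, we are left with $T=T_1$ or $T=T_\nu$.

By \eqref{e:extreme}, such a tensor is zero unless $\E$ is trivial. In that case $T=u\otimes\omega$ with $u\in\res_1$, or $T=\omega\otimes v$ with $v\in\res_1^*$, and correspondingly $\beta(T)=u$ or $\beta(T)=\pm v$. In the first case $u=dF$, where $F\in\mathcal{D}'_{E_u^*}$ by ellipticity and $XF=0$. By \eqref{e:extreme}, $F$ is constant and $u=0$. The second case is symmetric.
\end{proof}

We now apply this lemma twice.

\textbf{First variation.} Let $X\in\U$ be non-degenerate and let $Y$ be admissible. On $C^k$ the operator $\iota_\eps d_\eps$ is nilpotent, because $(\iota_Xd)^{j+1}=\iota_Xd\Lie_X^j$ for any vector field $X$. So its trace is zero for all small $\eps$, and \eqref{e:variation} gives $\tr(\Pi\iota_Yd|_{C^k})=0$. Lemma \ref{l:trace} with $S=d$ yields
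\begin{equation}\label{e:closed}
d\,\iota_X=0\quad\text{on }C^{k+1}.
\end{equation}
Non-degenerate vector fields are dense, so by continuity \eqref{e:closed} holds for every $X\in\U$.

\textbf{Second use of the variation.} We may therefore differentiate \eqref{e:closed} at a non-degenerate $X\in\U$. By \eqref{e:variation}, $d\,\Pi\iota_Y=0$ on $C^{k+1}$ for all admissible $Y$. For any endomorphism $E$ of $C^{k+1}$, it follows that
\[\tr\big(\Pi\iota_YEd|_{C^k}\big)=\tr\big(d\,\Pi\iota_YE|_{C^{k+1}}\big)=0.\]
Lemma \ref{l:trace} with $S=Ed$ shows that $\iota_XEd=0$ on $C^k$. Since $E$ is arbitrary, either $d=0$ on $C^k$ or $\iota_X=0$ on $C^{k+1}$. By \eqref{e:exact}, this means that $r_k=0$ or $m_k=0$. The proof of Theorem \ref{t:main} is complete. \qed

\begin{proof}[Proof of Corollary \ref{c:zeta}]
Apply Theorem \ref{t:main} and \eqref{e:order} to the trivial line bundle. The vanishing of the Euler characteristic and Poincar\'e duality give $\chi_k=\chi_{n-1-k}$. If $n$ is even, the terms $k$ and $n-1-k$ have opposite signs and cancel.
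\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fried}]
A unitary acyclic bundle is a finite direct sum of irreducible acyclic bundles. For each summand all the $\chi_k$ vanish. So Theorem \ref{t:main} and \eqref{e:exact} give the assertions about resonances. By \cite[Theorem 1.1]{BS}, for acyclic $\E$ there is a non-zero number attached to each Anosov vector field, which is constant along smooth families and equals $\zeta_\E(0)^{\pm1}$ whenever $0$ is not a resonance. The sign depends only on the dimensions of the invariant bundles. The components of $\A$ are connected by smooth paths, and the corollary follows.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Three-manifolds}
For the trivial bundle, $(\chi_0,\chi_1,\chi_2)=(1,b_1(M)-1,1)$. The generic order of vanishing is $b_1(M)-3$ if $b_1(M)>0$, and $-2$ if $b_1(M)=0$. Contact flows have order $b_1(M)-2$ by \cite{DZ17}, so they are not perfect when $b_1(M)>0$. The resonance that leaves zero under perturbation is the one found in \cite[Theorem 1.5]{CP20}.

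\subsection{Geodesic flows of 3-manifolds}
Let $\Sigma$ be a closed oriented hyperbolic 3-manifold with $b=b_1(\Sigma)\geq1$. Its unit tangent bundle $M=\Sigma\times S^2$ has Betti numbers $(1,b,b+1,b+1,b,1)$, so
\[(\chi_0,\dots,\chi_4)=(1,\,b-1,\,2,\,b-1,\,1).\]
The order of vanishing is $4-2b$ for the hyperbolic metric, and $4-b$ for its generic conformal perturbations \cite{CDDP}. By Corollary \ref{c:zeta}, it is $6-2b$ for an open and dense set of vector fields in the component of $\A$ that contains the geodesic flow. The same is true among those preserving the Liouville measure.

For an acyclic unitary bundle pulled back from a hyperbolic 3-manifold, Fried's formula holds near the geodesic vector field \cite{DGRS}. By Corollary \ref{c:fried}, it holds on an open and dense subset of the whole component.

\subsection{Suspensions}
Let $M$ be the mapping torus of a transitive Anosov diffeomorphism $F$ of a manifold $M_0$, with $F$ preserving orientations of $M_0$ and of its stable bundle. Let $a_k$ be the dimension of the kernel of $F^*-\mathrm{Id}$ on $H^k(M_0)$. The Wang sequence gives $b_k(M)=a_k+a_{k-1}$, so $\chi_k=a_k$. The generic order of vanishing near the suspension is thus $\sum_k(-1)^{k+\dim E_s}a_k$. For the suspension itself, the Lefschetz formula gives the same expression with the algebraic multiplicities of the eigenvalue $1$ in place of the $a_k$.

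\begin{thebibliography}{99}

\bibitem{A} T. Adachi, \emph{Closed orbits of an Anosov flow and the fundamental group}, Proc. Amer. Math. Soc. {\bf 100} (1987), 595--598.

\bibitem{BT} V. Baladi, M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier {\bf 57} (2007), 127--154.

\bibitem{BL} S. Becker, B. Lawton, \emph{Counterexamples to the ordinary Fried conjecture near hyperbolic metrics}, arXiv:2610.22281.

\bibitem{BS} J.-M. Bismut, S. Shen, \emph{Anosov vector fields and Fried sections}, Comm. Math. Phys. (2025), arXiv:2405.14583.

\bibitem{BV} C. Bonatti, M. Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems {\bf 24} (2004), 1295--1330.

\bibitem{CDDP} M. Ceki\'c, B. Delarue, S. Dyatlov, G. P. Paternain, \emph{The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds}, Invent. Math. {\bf 229} (2022), 303--394.

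\bibitem{CP20} M. Ceki\'c, G. P. Paternain, \emph{Resonant spaces for volume preserving Anosov flows}, Pure Appl. Anal. {\bf 2} (2020), 795--840. Numbering as in arXiv:1911.03881.

\bibitem{CP25} M. Ceki\'c, G. P. Paternain, \emph{Resonant forms at zero for dissipative Anosov flows}, Geom. Topol. (2025), arXiv:2211.06255.

\bibitem{CD} Y. Chaubet, N. V. Dang, \emph{Dynamical torsion for contact Anosov flows}, Anal. PDE (2024), arXiv:1911.09931.

\bibitem{DGRS} N. V. Dang, C. Guillarmou, G. Rivi\`ere, S. Shen, \emph{The Fried conjecture in small dimensions}, Invent. Math. {\bf 220} (2020), 525--579.

\bibitem{DR} N. V. Dang, G. Rivi\`ere, \emph{Topology of Pollicott-Ruelle resonant states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2020), arXiv:1703.08037.

\bibitem{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. {\bf 123} (1986), 537--611.

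\bibitem{DZ16} S. Dyatlov, M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 543--577.

\bibitem{DZ17} S. Dyatlov, M. Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. {\bf 210} (2017), 211--229.

\bibitem{FRS} F. Faure, N. Roy, J. Sj\"ostrand, \emph{Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J. {\bf 1} (2008), 35--81.

\bibitem{FS} F. Faure, J. Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. {\bf 308} (2011), 325--364.

\bibitem{F87} D. Fried, \emph{Lefschetz formulas for flows}, Contemp. Math. {\bf 58}, Part III (1987), 19--69.

\bibitem{GLP} P. Giulietti, C. Liverani, M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. {\bf 178} (2013), 687--773.

\bibitem{GB} Y. Guedes Bonthonneau, \emph{Perturbation of Ruelle resonances and Faure--Sj\"ostrand anisotropic space}, Rev. Un. Mat. Argentina {\bf 61} (2020), 63--72.

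\bibitem{HT} T. Humbert, Z. Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.

\bibitem{J} M. J\'ez\'equel, \emph{Properties of resonant states for generic smooth expanding maps}, arXiv:2607.25686.

\bibitem{KW} B. K\"uster, T. Weich, \emph{Pollicott-Ruelle resonant states and Betti numbers}, Comm. Math. Phys. {\bf 378} (2020), 917--941.

\bibitem{LP} T. Lefeuvre, R. Potrie, \emph{Propagation of regularity along unstable manifolds}, arXiv:2602.14558.

\bibitem{N} R. D. Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. {\bf 37} (1970), 473--478.

\bibitem{W} T. Weich, \emph{On the support of Pollicott-Ruelle resonant states for Anosov flows}, Ann. Henri Poincar\'e {\bf 18} (2017), 37--52.

\end{thebibliography}

\end{document}
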